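\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{{\R^d}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
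\newcommand{\cV}{\mathcal V}
\newcommand{\sV}{\mathsf V}
\newcommand{\eps}{\varepsilon}
\newcommand{\np}{\langle\psi\rangle}
\allowdisplaybreaks

\begin{document}
\title[Path-by-path uniqueness under the critical condition]{Path-by-path uniqueness for stochastic differential equations under the critical Ladyzhenskaya--Prodi--Serrin condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all exponents for which an $L^q_tL^p_x$ drift guarantees that, for almost every Brownian trajectory, an SDE with additive noise in $\Rd$ has exactly one solution from every initial time and point. They are given by $p\ge2$, $p>d$ and $d/p+2/q\le1$, and in this range the equation is strongly complete. For time-independent drifts, $L^d$ suffices when $d\ge3$ but not when $d\le2$. For small drifts in $C_tL^d_x$, even uniqueness of strong solutions can fail.
\end{abstract}
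\maketitle

\section{Introduction}
Let $d\ge1$, let $b:[0,\infty)\times\Rd\to\Rd$ be a Borel vector field, and let $W$ be a standard Brownian motion on a complete probability space $(\Omega,\cF,\PP)$. Once a trajectory of $W$ is fixed, the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
\dd Y_t=b(t,Y_t)\dd t+\dd W_t
\end{equation}
becomes an ordinary integral equation. By a solution on $[S,T]$ from $x$ we mean a measurable function $Y$ such that
\begin{equation}\label{ODE}
\int_S^T|b(r,Y_r)|\dd r<\infty,\qquad Y_t=x+\int_S^tb(r,Y_r)\dd r+W_t(\omega)-W_S(\omega),\quad t\in[S,T].
\end{equation}
Adaptedness plays no role in this definition. Uniqueness for \eqref{ODE}, for almost every $\omega$, is called \emph{path-by-path uniqueness}. It is strictly stronger than pathwise uniqueness \cite{SW}. It is called \emph{uniform} if one null set serves for all $S,T,x$.

Davie \cite{Davie} proved path-by-path uniqueness for bounded drifts, and Shaposhnikov \cite{Sh} gave a second proof based on the flow. Anzeletti, L\^e and Ling \cite{ALL} proved uniform path-by-path uniqueness and strong completeness under the condition of Krylov and R\"ockner \cite{KR}, that is, for
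\begin{equation}\label{KR}
b\in L^q_tL^p_x,\qquad p,q\in(2,\infty),\qquad \frac dp+\frac2q<1 .
\end{equation}
Equality in \eqref{KR} is the scaling-invariant case, known as the critical Ladyzhenskaya--Prodi--Serrin (LPS) condition. This article settles the critical case and all endpoints. The following statement is made precise in Section~\ref{sec:main}.

\smallskip
\textbf{\textsc{Theorem.}} \textit{Uniform path-by-path uniqueness holds for every $b\in L^q_tL^p_x$ if and only if
\begin{equation}\label{LPS}
p\ge2,\qquad p>d,\qquad \frac dp+\frac2q\le1 .
\end{equation}
It holds for every time-independent $b\in L^p(\Rd)$ if and only if $p\ge\max(2,d)$ and $(d,p)\ne(2,2)$. In all these cases \eqref{SDE} is strongly complete.}

\smallskip
\noindent\textbf{Discussion on the literature.}
The result of \cite{ALL} has been extended to multiplicative noise by Hao and L\^e \cite{HL}, and to fractional noise by Butkovsky, L\^e and Matsuda \cite{BLM}, under conditions of Krylov--R\"ockner type.

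At critical integrability, Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} obtained uniqueness in a class of flows with diffuse initial data. Krylov \cite{K21} proved strong well-posedness for time-independent $b\in L^d$, $d\ge3$. For $d\ge3$, R\"ockner and Zhao \cite{RZ} constructed strong solutions when $d/p+2/q=1$ with $p,q\in(2,\infty)$, and when $b\in C_tL^d_x$. They proved uniqueness among adapted solutions which satisfy a Krylov estimate, and asked in \cite[Remark 1.2(iii)]{RZ} whether this restriction can be dropped. We show that it can in their first case, and that it cannot in the second. Strong solutions for larger classes of drifts are constructed in \cite{KM,K22,LZ}, and Krylov \cite{K22} has unconditional pathwise uniqueness under additional assumptions. To our knowledge, path-by-path uniqueness from a prescribed point was not known in any critical space $L^q_tL^p_x$.

On the negative side, non-uniqueness for $d/p+2/q>1$ is known, see \cite{GG}. L\"u and R\"ockner \cite{LR} obtained non-uniqueness in law for divergence-free drifts in $C_tL^s_x$ with $s<d$. Luo and Zhao \cite{LZ} found a large drift in $L^\infty_tL^d_x$ which has no strong solution. Our endpoint example is small in $C_tL^d_x$ and has two strong solutions.

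We now describe the method. The argument of \cite{ALL} gains the power $\frac12(1-\frac dp-\frac2q)$ of the length of a time interval, and this power vanishes in the critical case. We gain a power of the size of the drift instead. Every solution of \eqref{ODE} turns out to satisfy
\begin{equation}\label{higher}
\int|b(t,Y_t)|^{1+\delta}\dd t<\infty
\end{equation}
for some $\delta>0$. Truncating $b$ at height $N$ therefore costs $N^{-\delta}$, while the flow of the truncated equation amplifies this error only by an arbitrarily small power of $N$. This last step combines Shaposhnikov's telescoping sum with the energy estimate of \cite{BFGM}.

As in \cite{ALL}, the starting point for \eqref{higher} is that $\psi=Y-W$ has finite variation. If $q<\infty$, then \eqref{higher} follows from Davie estimates slightly beyond the critical line. For $b\in L^d(\Rd)$ not even a logarithm may be lost. We prove that, almost surely,
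\[
\int_0^1f(W_t+\psi_t)\dd t\le C(\omega,f)\,\|f\|_{L^d}\Big(1+|\psi_0|+\int_0^1|\dot\psi_t|\dd t\Big)
\]
for all absolutely continuous $\psi$ at once, with $\E C(\cdot,f)$ bounded uniformly in $f$. This is an anticipating counterpart of the Aleksandrov--Krylov estimate \cite{K80}. The reason behind it is that $W+\psi$ can return often to a small cube only if $\psi$ changes direction, and the changes of direction of a rectifiable path are summable over all scales. The use of straight runs is inspired by Aizenman and Burchard \cite{AB}. The counting of cubes along a tree is in the spirit of Stolyarov \cite{St}.

\smallskip
\noindent\textbf{Structure of paper.}
Section~\ref{sec:main} contains the statements. Section~\ref{sec:davie} extends and localizes the Davie estimates, and Section~\ref{sec:path} turns them into bounds which hold for all $\psi$ simultaneously. Well-posedness is proved in Section~\ref{sec:proof}, and the counterexamples are constructed in Section~\ref{sec:counter}.

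\smallskip
\noindent\textbf{Frequently used notation.}
We write $\|\cdot\|_m$ for the norm of $L^m(\Omega)$. We put $\LL^q_p([0,T])=L^q([0,T];L^p(\Rd))$ and $\LL^q_p=\LL^q_p([0,1])$. Closed balls are denoted by $B(x,R)$, and $B_R=B(0,R)$. For a path $\psi$ we put $\psi_{s,t}=\psi_t-\psi_s$ and denote by $[\psi]_I$ its total variation on $I$. We also put
\[
\np=1+|\psi_0|+[\psi]_{[0,1]} .
\]
The oscillation of a path on $I$ is the diameter of the image of $I$.

For $j\ge0$ let $r_j=2^{-j}$. Let $\cD_j$ be the partition of $[0,1)$ into half-open intervals of length $r_j^2$, and let $\cQ_j$ be the partition of $\Rd$ into dyadic cubes of side $r_j$. We call $j$ the level. The left endpoint of $I$ is $t_I$, the centre of $Q$ is $x_Q$, and $Q_j(x)$ is the cube of level $j$ containing $x$. The parents of $I$ and $Q$ are $\hat I$ and $\hat Q$. Positive constants $C,c$ may change from line to line.

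\section{Main results}\label{sec:main}
We use the terminology of \cite{ALL}.

\begin{definition}
\emph{Uniform path-by-path uniqueness} holds for \eqref{SDE} if, for almost every $\omega$, problem \eqref{ODE} has exactly one solution for all $0\le S<T$ and $x\in\Rd$. The equation is \emph{strongly complete} if there is a random field $(X^{s,x}_t)_{0\le s\le t,\,x\in\Rd}$ with the following properties for almost every $\omega$: it is jointly continuous, each $X^{s,x}_\cdot$ is a solution from $x$ at time $s$, and $X^{s,x}_t=X^{u,X^{s,x}_u}_t$ whenever $s\le u\le t$.
\end{definition}

\begin{assumption}\label{ass}
For every $T>0$ we have
\[
|b(t,x)|\le g(x)+h_1(t,x)+\dots+h_n(t,x)\quad\text{a.e. on }[0,T]\times\Rd .
\]
Here $0\le h_i\in\LL^{q_i}_{p_i}([0,T])$, the pairs $(p_i,q_i)\in[1,\infty]^2$ satisfy \eqref{LPS}, $0\le g\in L^d(\Rd)$, and $g=0$ if $d\le2$.
\end{assumption}

\begin{theorem}\label{thm.main}
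Under Assumption~\ref{ass} there are a random field $X$ and an event $\Omega_b$ of full probability such that the following holds for every $\omega\in\Omega_b$.
\begin{enumerate}[(A)]
\item {[Strong completeness]} $X(\omega)$ is a jointly continuous semiflow of solutions of \eqref{ODE} over $[0,\infty)$. The maps $x\mapsto X^{s,x}_t(\omega)$ are homeomorphisms of $\Rd$. They are locally $\kappa$-H\"older continuous for every $\kappa\in(0,1)$, locally uniformly in $(s,t)$.
\item {[Uniform path-by-path uniqueness]} For all $S,T,x$, the only solution of \eqref{ODE} is $X^{S,x}_\cdot(\omega)$.
\end{enumerate}
Moreover, each $X^{s,x}$ is a strong solution of \eqref{SDE}. In particular, pathwise uniqueness holds among all weak solutions.
\end{theorem}

The function $g$ cannot be allowed to depend on time, even continuously.

\begin{theorem}\label{thm.endpoint}
Let $d\ge1$ and $\eps>0$. There is $b\in C([0,1];L^d(\Rd))$ with $\sup_t\|b(t,\cdot)\|_{L^d}\le\eps$ for which \eqref{SDE} has two strong solutions $Y^\pm$ satisfying
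\[
Y^\pm_0=0,\qquad Y^\pm_1=W_1\pm e_1,\qquad\E\int_0^1|b(t,Y^\pm_t)|\dd t<\infty .
\]
For each $t$ the field $b(t,\cdot)$ is smooth and compactly supported, and it is divergence-free if $d\ge2$.
\end{theorem}

The restrictions in low dimension are needed as well.

\begin{theorem}\label{thm.low}
Uniform path-by-path uniqueness fails
\begin{enumerate}[(a)]
\item in dimension one, for some time-independent $b\in L^p(\R)$, whenever $1\le p<2$;
\item in dimension two, for $b(x)=e_1|x|^{-1}(\log\frac1{|x|})^{-3/4}\1_{0<|x|<1/2}$, which belongs to $L^2(\R^2)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge1$ and $p,q\in[1,\infty]$. Uniform path-by-path uniqueness holds for every $b\in\bigcap_{T>0}\LL^q_p([0,T])$ if and only if \eqref{LPS} holds. It holds for every time-independent $b\in L^p(\Rd)$ if and only if $p\ge\max(2,d)$ and $(d,p)\ne(2,2)$.
\end{corollary}

\begin{remark}
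In Theorem~\ref{thm.low}, solutions branch at random times, as they do for skew Brownian motion \cite{BK}. That theorem makes no claim about uniqueness from a fixed deterministic time and point.
\end{remark}

\section{Davie estimates}\label{sec:davie}
We call a pair $(p,q)$ \emph{critical} if $2\le p<\infty$, $2<q\le\infty$ and $d/p+2/q=1$. Fix such a pair, and let $\|f\|_{(\lambda)}$ be the norm of $f$ in $\LL^{q/\lambda}_{p/\lambda}$. Thus $\lambda<1$ is subcritical and $\lambda>1$ is supercritical.

We use one result from \cite{ALL}, namely its Proposition 3.1. If $p',q'\in(2,\infty)$, $d/p'+2/q'<1$, $m\ge1$, and $f\in\LL^{q'}_{p'}$ is bounded and continuous, then
\begin{equation}\label{davie}
\Big\|\int_0^1[f(t,W_t+x)-f(t,W_t+y)]\dd t\Big\|_m\le C(d,p',q',m)\|f\|_{\LL^{q'}_{p'}}|x-y| .
\end{equation}

Let $f\in C_c([0,1]\times\Rd)$ and $\vartheta\in(0,1)$. For $I\in\cD_j$ and $Q\in\cQ_j$ define
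\begin{gather*}
A_I(x)=\int_If(t,x+W_{t_I,t})\dd t,\\
Z_{I,Q}=\sup_{x\in Q}\Big(|A_I(x)|+\sup_{0<|y-x|\le r_j}\frac{|A_I(x)-A_I(y)|}{(|x-y|/r_j)^\vartheta}\Big).
\end{gather*}
These variables depend only on the increments of $W$ on $I$.

\begin{lemma}\label{lem.davie}
If $\lambda>1$ is close enough to $1$, depending on $\vartheta$, then for every $m\ge1$
\[
\|Z_{I,Q}\|_m\le Cr_j^{2-\lambda}\sum_{l\ge1}e^{-l}\|f\1_{I\times B(x_Q,lr_j)}\|_{(\lambda)} ,
\]
where $C$ does not depend on $f,j,I,Q$.
\end{lemma}
\begin{proof}
By Brownian scaling we may take $j=0$. Write $A=A_{[0,1)}$. For $1\le\lambda'\le3/2$, H\"older's inequality with the Gaussian density gives
\[
\sup_{s,x}\E\int_s^1|f|(t,x+W_{s,t})\dd t\le C\|f\|_{(\lambda')} .
\]
By the Markov property (Khasminskii's argument), it follows that
\begin{equation}\label{khas}
\|A(x)\|_m\le C\|f\|_{(\lambda')} .
\end{equation}

Let $\lambda_0<1<\lambda<\lambda_1=3/2$ and normalize $\|f\|_{(\lambda)}=1$. The truncation $f_a=(f\wedge a)\vee(-a)$ satisfies $\|f_a\|_{(\lambda_0)}\le a^{1-\lambda_0/\lambda}$ and $\|f-f_a\|_{(\lambda_1)}\le a^{1-\lambda_1/\lambda}$. Apply \eqref{davie} to $f_a$, with a large finite time exponent if $q=\infty$, and apply \eqref{khas} to $f-f_a$. This gives
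\[
\|A(x)-A(y)\|_m\le C\inf_{a>0}\big(a^{1-\lambda_0/\lambda}|x-y|+a^{1-\lambda_1/\lambda}\big)\le C|x-y|^{\frac{\lambda_1-\lambda}{\lambda_1-\lambda_0}} .
\]
The last exponent exceeds $\vartheta$ when $\lambda_0$ and $\lambda$ are close to $1$. Since $m$ is arbitrary, Kolmogorov's criterion yields $\|Z_{I,Q}\|_m\le C\|f\|_{(\lambda)}$.

To localize, use a continuous partition of unity to write $f=\sum_{l\ge1}f_l$, where $|f_l|\le|f|$ and $f_l$ is supported in $\{l-2\le|x-x_Q|\le l\}$. The variable $Z_{I,Q}$ built from $f_l$ vanishes unless $\sup_{t\le1}|W_t|\ge l-C$. The claim follows from the Cauchy--Schwarz inequality and the Gaussian tail of this supremum.
\end{proof}

Let $\psi$ be continuous and put $Y=W+\psi$. Freeze $\psi$ on finer and finer grids. Since $f$ is uniformly continuous, we get for $I\in\cD_j$
\begin{equation}\label{expansion}
\int_If(t,Y_t)\dd t=A_I(Y_{t_I})+\sum_{l>j}\ \sum_{J\in\cD_l,\,J\subset I}\big[A_J(Y_{t_J})-A_J(Y_{t_J}-\psi_{t_{\hat J},t_J})\big].
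\end{equation}
For $J\in\cD_l$ we measure the shift in this sum by
\[
v_J=\min\big(1,[\psi]_{\hat J}/r_l\big).
\]

\section{Path-by-path estimates}\label{sec:path}
We pass from continuous to Borel functions by the following observation. Let $\|\cdot\|$ be a finite sum of mixed Lebesgue norms with finite exponents. If $f\ge0$ is Borel and $\|f\|<K$, then
\begin{equation}\label{cover}
f\le\sum_nf_n\ \text{ everywhere, for some }0\le f_n\in C_c\text{ with }\sum_n\|f_n\|<K .
\end{equation}
Indeed, density of $C_c$ gives this outside a null set. Each bounded part of that null set lies in a bounded open set $U$ with $\|\1_U\|$ as small as we like. Finally, $\1_U$ is an increasing limit of functions in $C_c$, both pointwise and in norm.

\subsection{Finite time exponent}

\begin{lemma}\label{lem.finite}
Let $(p,q)$ be critical with $q<\infty$. There is $\lambda>1$ with the following properties.
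\begin{enumerate}[(i)]
\item For $f\in C_c([0,1]\times\Rd)$ there is a random variable $\Xi(f)$ with $\E\,\Xi(f)\le C\|f\|_{(\lambda)}$ such that, for all $j\ge0$ and all families $(\psi^I)_{I\in\cD_j}$ of continuous paths of finite variation,
\[
\sum_{I\in\cD_j}\Big|\int_I[f(t,W_t+\psi^I_t)-f(t,W_t+\psi^I_{t_I})]\dd t\Big|\le\Xi(f)\,r_j^{\frac1{2q}}\Big(1+\sum_{I\in\cD_j}[\psi^I]_I\Big).
\]
\item For Borel $0\le h\in\LL^q_p$ there is a finite random variable $\xi$ such that, almost surely, $\int_0^1h(t,W_t+\psi_t)^\lambda\dd t\le\xi\np$ for all continuous $\psi$ of finite variation.
\end{enumerate}
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem.davie} with $\vartheta=1-1/q$ and $\lambda<1+1/(2q)$. For $J\in\cD_l$ put $Z_J=\sup_{Q\in\cQ_l}Z_{J,Q}$. If $m\ge\max(p,q)$, Minkowski's inequality gives
\[
\Big(\sum_{Q\in\cQ_l}\|f\1_{J\times B(x_Q,kr_l)}\|_{(\lambda)}^m\Big)^{1/m}\le Ck^d\|f\1_J\|_{(\lambda)} .
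\]
Hence $\|Z_J\|_m\le Cr_l^{2-\lambda}\|f\1_J\|_{(\lambda)}$. Consequently $U_l=(\sum_{J\in\cD_l}Z_J^{q/\lambda})^{\lambda/q}$ satisfies $\E U_l\le Cr_l^{2-\lambda}\|f\|_{(\lambda)}$.

Apply \eqref{expansion} to each $\psi^I$ and put $V=\sum_I[\psi^I]_I$. The term indexed by $J$ is at most $2Z_Jv_J^\vartheta$ in absolute value. Moreover $\sum_{J\in\cD_l}v_J\le4V/r_l$ and $\vartheta\ge1-\lambda/q$. By H\"older's inequality, level $l$ contributes at most $2U_l(4V/r_l)^{1-\lambda/q}$. So the inequality in (i) holds with
\[
\Xi(f)=8\sum_{l\ge0}r_l^{\frac\lambda q-1-\frac1{2q}}U_l .
\]
The bound on $\E\,\Xi(f)$ follows from $1-\lambda+\frac\lambda q-\frac1{2q}>0$.

Since $U_0\le\Xi(f)$, the case $j=0$ gives $|\int_0^1f(t,W_t+\psi_t)\dd t|\le2\Xi(f)\np$. To obtain (ii), apply \eqref{cover} to $h^\lambda$, noting that $\|h^\lambda\|_{(\lambda)}=\|h\|_{\LL^q_p}^\lambda$.
\end{proof}

\subsection{Time-independent functions in \texorpdfstring{$L^d$}{Ld}}
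In this subsection $d\ge3$. Take $(p,q)=(d,\infty)$ and $\vartheta=\frac{2d+1}{2d+2}$, and fix $\lambda$ as in Lemma~\ref{lem.davie}. Fix $\alpha\in(0,\frac1{8d}]$ with $1+2\alpha<\lambda$. For absolutely continuous $\psi$ define
\[
\cV_j=\cV_j(\psi)=\int_0^1|\dot\psi_t|\min(1,r_j|\dot\psi_t|)^\alpha\dd t .
\]
This is the variation of $\psi$, with speeds below $2^j$ discounted. For $i\le j$ and $0<a\le1$,
\begin{equation}\label{V}
\cV_j\le\cV_i\le2^{\alpha(j-i)}\cV_j,\qquad\int_0^1|\dot\psi_t|\1_{|\dot\psi_t|>a2^j}\dd t\le a^{-\alpha}\cV_j .
\end{equation}

\begin{proposition}\label{prop.Ld}
There is $C=C(d)$ with the following property. Let $k\ge0$ be an integer and let $f\ge0$ be a Borel function on $\Rd$ with
\[
\|f\|_{L^d}+4^{\alpha k}\|f\|_{L^{d/(1+2\alpha)}}<K .
\]
Then there is a random variable $\xi\ge0$ with $\E\xi\le C$ such that, almost surely, for all absolutely continuous $\psi$,
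\[
\int_0^1f(W_t+\psi_t)\dd t\le CK\big(\cV_k(\psi)+\xi\,2^{-\alpha k}\np\big).
\]
\end{proposition}

We prepare three lemmas. The first bounds sums of independent variables over a set of times which may be chosen after the variables are seen. For $S\subset\cD_j$ and $i\le j$, let $n_i(S)$ be the number of intervals of $\cD_i$ which contain an element of $S$. Put
\[
H(S)=\sum_{i=0}^j2^{(j-i)/4}n_i(S).
\]
Then $H$ is increasing in $S$, and $H(S)\ge|S|$.

\begin{lemma}\label{lem.entropy}
Let $(\eta_I)_{I\in\cD_j}$ be independent nonnegative variables with $\|\eta_I\|_m\le c_m<\infty$ for all $m$. There are an absolute constant $C_0$ and a random variable $\zeta\ge0$ such that
\[
\sum_{I\in S}\eta_I\le C_0c_{16}H(S)+\zeta\qquad\text{for all }S\subset\cD_j .
\]
All moments of $\zeta$ are bounded in terms of $(c_m)$ alone.
\end{lemma}
\begin{proof}
We may assume $c_{16}=1$. Identify $S$ with integers $1\le i_1<\dots<i_n\le4^j$. Put $i_0=0$ and $G(S)=\sum_l(i_l-i_{l-1})^{1/8}$. If $4^a\le i_l-i_{l-1}<4^{a+1}$, then $i_l$ is the first element of $S$ in its ancestor of level $j-a$. Hence $G(S)\le2H(S)$.

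For an integer $a\ge0$, let $\zeta_a\ge0$ be the maximum of $|S|-C_14^{-a}G(S)$ over all $S\subset\{I:\eta_I>2^a\}$. We sum over the gaps $i_l-i_{l-1}$, using independence and $\sum_{g\ge1}e^{-cg^{1/8}}\le8!\,c^{-8}$. This gives
\[
\E(e^{\zeta_a}-1)\le\sum_{n\ge1}\rho_a^n,\qquad\rho_a=e\,8!\,C_1^{-8}\,2^{16a}\max_I\PP(\eta_I>2^a).
\]
For a large absolute constant $C_1$ we have $\rho_a\le1/2$, and so $\E\zeta_a^m\le2\,m!\,\rho_a$. Also $\rho_a$ decays faster than every power of $2^{-a}$. Therefore $\zeta=\sum_a2^{a+1}\zeta_a$ has bounded moments. For arbitrary $S$,
\[
\sum_{I\in S}\eta_I\le|S|+\sum_{a\ge0}2^{a+1}\#\{I\in S:\eta_I>2^a\}\le H(S)+\sum_{a\ge0}2^{a+1}\big(2C_14^{-a}H(S)+\zeta_a\big).\qedhere
\]
\end{proof}

The second lemma cuts $\psi$ into nearly straight pieces. Its proof uses a form of the truncated variation of \cite{Lo}.

\begin{lemma}\label{lem.breaks}
Let $\eta\in(0,1)$ and let $\psi$ be absolutely continuous. There are finite sets $\cB_j\subset[0,1]$, $j\ge0$, with
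\begin{equation}\label{breaks}
\sum_{j\ge i}r_j|\cB_j|\le C(\eta)\cV_i\qquad\text{for all }i\ge0
\end{equation}
and the following property. Let $\Pi_j$ be the partition into half-open intervals obtained by cutting $\cD_j$ at the points of $\cB_j$. If $u\le v\le w$ lie in one piece of $\Pi_j$, then
\begin{equation}\label{flat}
|\psi_{u,v}|+|\psi_{v,w}|\le|\psi_{u,w}|+\eta r_j .
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi$ be continuous and of finite variation, and let $a>0$. Let $G(a)$ be the maximum of $\sum_{l=0}^n|\phi_{t_l,t_{l+1}}|-an$ over $n\ge0$ and $0=t_0\le\dots\le t_{n+1}=1$. It is attained because only $n\le[\phi]_{[0,1]}/a$ matters. Let $n(a)$ be the value of $n$ for a maximizer. Then $0\le G\le[\phi]_{[0,1]}$ and $G(a/2)\ge G(a)+an(a)/2$, so
\begin{equation}\label{tv}
\sum_{l\ge0}a2^{-l}n(a2^{-l})\le2[\phi]_{[0,1]} .
\end{equation}
Let $u\le v\le w$ lie in one interval of the maximizer. Inserting these three points cannot increase the maximum. By the triangle inequality, $|\phi_{u,v}|+|\phi_{v,w}|\le|\phi_{u,w}|+3a$.

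Let $\cB_j$ be a set of minimal cardinality for which \eqref{flat} holds. Fix $i$ and put $\phi=\int_0^\cdot\dot\psi_t\1_{|\dot\psi_t|>\eta2^i/4}\dd t$. For $j\ge i$, the variation of $\psi-\phi$ on an interval of $\cD_j$ is at most $\eta r_j/4$. So cutting at the points of the maximizer for $\phi$ and $a=\eta r_j/6$ gives \eqref{flat}. Thus $|\cB_j|\le n(\eta r_j/6)$, and \eqref{breaks} follows from \eqref{tv} and \eqref{V}.
\end{proof}

The third lemma says that many visits of $Y=W+\psi$ to a cube force many cuts nearby. This is where $d\ge3$ is needed. For $Q\in\cQ_j$ put
\[
S(Q)=\{I\in\cD_j:Y_t\in Q\text{ for some }t\in I\}.
\]

\begin{lemma}\label{lem.visits}
There are $\Lambda=\Lambda(d)$, $C=C(d)$ and a random variable $\xi\ge1$ with finite moments of all orders such that, almost surely, the following holds for all absolutely continuous $\psi$. Take the sets $\cB_i$ of Lemma~\ref{lem.breaks} with $\eta=\Lambda^{-3}$, and put
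\[
\beta_i(x)=\#\{t\in\cB_i:|Y_t-x|\le5\Lambda^2r_i\}.
\]
Then for all $j\ge0$ and $x\in\Rd$,
\begin{equation}\label{visits}
r_jH\big(S(Q_j(x))\big)\le C\xi\np r_j^{1/2}+C\max_{i\le j}2^{-(j-i)/2}r_i\beta_i(x).
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1: good intervals.} Let $\Lambda=2^\ell\ge d$. For $I\in\cD_j$, let $O_I$ be the largest number of non-overlapping subintervals of $I$ on each of which $W$ has oscillation at least $\Lambda r_j$. Call $I$ \emph{good} if $O_I=0$ and if, for every line $L$, the path $W$ comes within $2d\,r_{j+\ell}$ of $L$ on at most $\Lambda^{1/4}$ of the intervals of $\cD_{j+\ell}$ contained in $I$. Put
\[
\eta_I=O_I+\Lambda^2\1_{I\text{ is not good}} .
\]
We claim that $\eta_I$ has all moments and that $\|\eta_I\|_{16}\to0$ as $\Lambda\to\infty$.

The strong Markov property gives $\PP(O_I\ge n)\le(Ce^{-c\Lambda^2})^n$. For the condition on lines, rescale so that $I=[0,\Lambda^2)$ and $W_0=0$. Outside an event of probability at most $C\Lambda^2\exp(-c\Lambda^{1/10})$, the oscillation of $W$ on each $[i,i+1]$ is at most $\Lambda^{1/20}$. In that case $W$ stays in $B_{\Lambda^3}$. Choose at most $\Lambda^C$ lines such that, for every line $L$, the set $L\cap B_{2\Lambda^3}$ lies within distance $1$ of one of them. If the condition on lines fails and $\Lambda$ is large, then one of the chosen lines $L$ satisfies
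\[
\chi_L:=\#\{0\le i<\Lambda^2:\operatorname{dist}(W_i,L)\le2\Lambda^{1/20}\}>\Lambda^{1/4}.
\]
Project onto a two-dimensional plane orthogonal to $L$. For any starting point of $W$, this shows $\E\chi_L\le1+C\Lambda^{1/10}\sum_{1\le i<\Lambda^2}i^{-1}\le C\Lambda^{1/8}$. By the Markov property $\E\chi_L^m\le m!(C\Lambda^{1/8})^m$, so $\PP(\chi_L>\Lambda^{1/4})\le C_m\Lambda^{-m/8}$ for every $m$. A union bound proves the claim.

\textit{Step 2: a recursion.} Fix $x$. Let $N_j$ be the number of pieces of $\Pi_j$ on which $Y$ meets $Q_j(x)$. In each of the pieces counted by $N_{j+\ell}$ choose a time at which $Y\in Q_{j+\ell}(x)$, and list these times as $t_1<t_2<\dotsb$. We sort the indices $n$ into three classes.

(a) \emph{$t_n$ is the first listed time in its piece of $\Pi_j$.} There are at most $N_j$ such indices.

(b) \emph{$t_{n-1}$ and $t_n$ lie in one piece of $\Pi_j$, but in different intervals of $\cD_{j+\ell}$.} An interval $I\in\cD_j$ which is not good contributes at most $\Lambda^2$ such indices. Now take a piece of $\Pi_j$ inside a good interval, and let $u,w$ be its first and last listed times. Then $|\psi_{u,w}|\le|Y_{u,w}|+|W_{u,w}|\le2\Lambda r_j$. By \eqref{flat}, $\psi([u,w])$ lies in an ellipsoid with foci $\psi_u,\psi_w$ whose minor semi-axes are at most
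\[
\tfrac12(4\Lambda\eta+\eta^2)^{1/2}r_j\le2r_{j+\ell}.
\]
So there is one line such that $W=Y-\psi$ is within $2d\,r_{j+\ell}$ of it at all listed times in $[u,w]$. The piece therefore contributes at most $\Lambda^{1/4}$ indices.

(c) \emph{$t_{n-1}$ and $t_n$ lie in one piece of $\Pi_j$ and in one interval of $\cD_{j+\ell}$.} Then $(t_{n-1},t_n]$ contains a point of $\cB_{j+\ell}$. Inside a given $I\in\cD_j$, the oscillation of $W$ on $[t_{n-1},t_n]$ is at least $\Lambda r_j$ for at most $O_I$ indices. For the other indices, $|\psi_{t_{n-1},t_n}|\le2\Lambda r_j$, and \eqref{flat} gives $|Y-x|\le5\Lambda r_j=5\Lambda^2r_{j+\ell}$ on $[t_{n-1},t_n]$. In total there are at most $\beta_{j+\ell}(x)$ of these.

Adding up, we obtain
\begin{equation}\label{recursion}
N_{j+\ell}\le2\Lambda^{1/4}N_j+\sum_{I\in S(Q_j(x))}\eta_I+\beta_{j+\ell}(x).
\end{equation}

\textit{Step 3: conclusion.} Put $M_j=\max_{i\le j}2^{-i/2}N_i$. Since $n_i(S(Q_j(x)))\le N_i$, we have
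\begin{equation}\label{HM}
H\big(S(Q_j(x))\big)\le7\cdot2^{j/2}M_j .
\end{equation}
Fix $\Lambda$ so large that $\|\eta_I\|_{16}\le1$ and $(2\Lambda^{1/4}+7C_0)\Lambda^{-1/2}\le1/2$. Lemma~\ref{lem.entropy}, applied to $(\eta_I)_{I\in\cD_j}$, provides variables $\zeta_j$ which do not depend on $x$ or $\psi$. Put $\xi=1+\sum_j2^{-j/2}\zeta_j$. Then \eqref{recursion} gives
\[
2^{-(j+\ell)/2}N_{j+\ell}\le\tfrac12M_j+\xi+2^{-(j+\ell)/2}\beta_{j+\ell}(x).
\]
For $j<\ell$ we have $N_j\le4^j+|\cB_j|\le C\np$. Hence $M_j\le C\xi\np+2\max_{i\le j}2^{-i/2}\beta_i(x)$ for all $j$. Together with \eqref{HM} this is \eqref{visits}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop.Ld}}]
By \eqref{cover} we may assume that $f\in C_c(\Rd)$, $f\ge0$ and $f\not\equiv0$. All constants below depend only on $d$.

\textit{Step 1: weights.} Let $M$ be the Hardy--Littlewood maximal operator, and put $f^*=(Mf^{d/\lambda})^{\lambda/d}$. For $Q\in\cQ_j$ put $\theta_Q=r_j\inf_Qf^*$. Then $\theta_Q\le\|f^*\|_{L^d}$, and for $a>0$
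\[
\#\{Q:\theta_Q>a\}\le\sum_jr_j^{-d}\,|\{f^*>a/r_j\}|\le Ca^{-d}\|f^*\|_{L^d}^d .
\]
Let $p_1=d/(1+2\alpha)$. Then $\sum_{Q\in\cQ_j}\theta_Q^{p_1}\le r_j^{p_1-d}\|f^*\|_{L^{p_1}}^{p_1}$. As $d>p_1>d/\lambda$, the maximal inequality gives
\begin{equation}\label{theta}
\Big(\sum_{j\ge0}\sum_{Q\in\cQ_j}\theta_Q^{d+1}\Big)^{\frac1{d+1}}\le C\|f\|_{L^d},\qquad\Big(\sum_{Q\in\cQ_j}\theta_Q^{d+1}\Big)^{\frac1{d+1}}\le C4^{\alpha j}\|f\|_{L^{p_1}} .
\end{equation}

Lemma~\ref{lem.davie} shows that $\|Z_{I,Q}\|_m\le C_mr_j\theta_Q$. For $I\in\cD_j$ let $r_jw_I$ be the oscillation of $W$ on $I$. For fixed $Q\in\cQ_j$, the variables
\[
\eta_{I,Q}=1+\Big(\frac{Z_{I,Q}}{r_j\theta_Q}\Big)^{\frac1{1-\vartheta}}+w_I^{2d/\alpha},\qquad I\in\cD_j,
\]
are independent, with moments bounded uniformly in $f,j,I,Q$. Let $\zeta_Q$ be the variable given for them by Lemma~\ref{lem.entropy}. Summing high moments over all $j$ and $Q\in\cQ_j$, we see that $\sup_{j,Q}r_j^{1/2}(1+|x_Q|)^{-1}\zeta_Q$ has bounded moments. If $S(Q)\ne\emptyset$, then $1+|x_Q|\le C(1+\sup_{t\le1}|W_t|)\np$.

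We can therefore enlarge the variable $\xi$ of Lemma~\ref{lem.visits}, keeping $\E\xi\le C$, so that $r_j\zeta_Q\le\xi\np r_j^{1/2}$ whenever $S(Q)\neq\emptyset$. Put
\[
\sV_j=\cV_j+\xi\np r_j^\alpha .
\]
As in \eqref{V}, $\sV_j\le\sV_i\le2^{\alpha(j-i)}\sV_j$ for $i\le j$. By \eqref{breaks}, $r_i\beta_i(x)\le C\sV_i$. So \eqref{visits} and Lemma~\ref{lem.entropy} give, for all $Q\in\cQ_j$,
\begin{equation}\label{weights}
r_j\sum_{I\in S(Q)}\eta_{I,Q}\le C\sV_j .
\end{equation}
The rest of the proof is deterministic.

\textit{Step 2: few cubes carry much variation.} For $j\ge1$ and $Q\in\cQ_j$ put
\[
\mu(Q)=\sum_{J\in\cD_j:\,Y_{t_J}\in Q}r_jv_J=\sum_{J\in\cD_j:\,Y_{t_J}\in Q}\min(r_j,[\psi]_{\hat J}).
\]
We claim that for every $i_0\ge1$,
\begin{equation}\label{mu}
\sum_{j\ge i_0}\sum_{Q\in\cQ_j}\mu(Q)^{1+4\alpha}\le C\sV_{i_0}^{1+4\alpha}.
\end{equation}
Write $\sV=\sV_{i_0}$, and consider only cubes of level at least $i_0$. By \eqref{weights}, $\mu(Q)\le r_j|S(Q)|\le C\sV$. Fix $n\ge2$ and call $Q$ \emph{large} if $\mu(Q)>\sV/n$. It suffices to show that there are at most $Cn^{1+3\alpha}$ large cubes.

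Put $a=c_12^{i_0}/n$ and $R=C_1n^{\alpha/(2d)}$, with $c_1\le1/4$ small and $C_1\ge1$ large. Let $\nu_0$ be the measure $|\dot\psi_t|\1_{|\dot\psi_t|>a}\dd t$ on $[0,1]$, and let $\nu$ be its image under $Y$. By \eqref{V}, $\nu(\Rd)\le Cn^\alpha\sV$. Let $Q\in\cQ_j$ be large. In the sum defining $\mu(Q)$ we use
\[
\min(r_j,[\psi]_{\hat J})\le4ar_j^2+\min(r_j,\nu_0(\hat J)).
\]
The terms $4ar_j^2$ add up to at most $Cc_1\sV/n\le\sV/(3n)$. By \eqref{weights} for $\hat Q$, the intervals with $w_{\hat J}>R$ contribute at most $CR^{-2d/\alpha}\sV\le\sV/(3n)$. For each remaining $J$, choose a subinterval of $\hat J$ which contains $t_J$ and has $\nu_0$-measure $\min(r_j,\nu_0(\hat J))$. On this subinterval
\[
|Y-Y_{t_J}|\le r_j+4ar_j^2+2Rr_j\le4Rr_j .
\]
Each time belongs to at most four of these subintervals. Hence the $4Rr_j$-neighbourhood of $Q$ has $\nu$-measure at least $\sV/(12n)$.

Call a cube $Q'$ \emph{heavy} if $\nu(Q')\ge c_2\sV/(nR^d)$. If $c_2$ is small, we can attach to each large $Q\in\cQ_j$ a heavy $Q'\in\cQ_j$ within distance $4Rr_j$ of it. Each $Q'$ is attached to at most $CR^d$ large cubes.

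The heavy cubes form a forest under inclusion. A family of disjoint heavy cubes has at most $n'=Cn^{1+\alpha}R^d$ members. So there are at most $n'$ heavy cubes on each level, and at most $2n'$ heavy cubes of level greater than $i_0$ have a heavy sibling. Let $D=\lceil C_2\log n\rceil$, with $C_2$ large. Call a heavy cube \emph{regular} if its level is at least $i_0+D$, and if neither it nor any of its $D-1$ nearest ancestors has a heavy sibling. A non-regular heavy cube of level at least $i_0+D$ is determined by two data: the smallest cube containing it which has a heavy sibling, and the difference of their levels, which is less than $D$. So at most $3Dn'$ heavy cubes are not regular.

Suppose that a regular $Q'$ is attached to a large $Q\in\cQ_j$, and take $x\in Q$. The left side of \eqref{visits} exceeds $\sV/n$. On its right side, the first term and the terms with $j-i>D$ are at most $C2^{-D/4}\sV$, which is less than $\sV/(2n)$ by the choice of $C_2$. Therefore there is $l\in\{0,\dots,D\}$ such that, with $i=j-l$,
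\[
2^{-l/2}r_i\beta_i(x)\ge c\sV/n .
\]
Let $P\in\cQ_i$ contain $Q'$. Then
\[
\beta_i(x)\le\beta(P):=\#\{t\in\cB_i:\operatorname{dist}(Y_t,P)\le CRr_i\}.
\]
By regularity, $Q'$ is the only heavy cube $l$ levels below $P$, so the pair $(P,l)$ determines $Q'$. By \eqref{breaks}, the number of such pairs is at most
\[
\frac{Cn}{\sV}\sum_{l\ge0}2^{-l/2}\sum_{i\ge i_0}\sum_{P\in\cQ_i}r_i\beta(P)\le\frac{CnR^d}{\sV}\sum_{i\ge i_0}r_i|\cB_i|\le CnR^d .
\]
Altogether there are at most $CR^d(Dn'+nR^d)\le Cn^{1+2\alpha}\log n$ large cubes. This proves \eqref{mu}.

\textit{Step 3: summation.} Use \eqref{expansion} with $I=[0,1)$. If $J\in\cD_j$ and $Y_{t_J}\in Q\in\cQ_j$, the term indexed by $J$ is at most $Z_{J,Q}v_J^\vartheta$. For $v_J<1$ this is the definition of $Z_{J,Q}$, and for $v_J=1$ it holds because $A_J\ge0$. By H\"older's inequality and \eqref{weights}, the terms belonging to $Q$ add up to at most
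\[
\theta_Q\Big(r_j\sum_{J\in S(Q)}\eta_{J,Q}\Big)^{1-\vartheta}\mu(Q)^\vartheta\le C\theta_Q\sV_j^{1-\vartheta}\mu(Q)^\vartheta .
\]
Note that $\vartheta\frac{d+1}d=1+\frac1{2d}\ge1+4\alpha$. By H\"older's inequality and \eqref{mu}, any family of cubes of levels at least $i_0$ contributes at most $C\sV_{i_0}(\sum\theta_Q^{d+1})^{1/(d+1)}$, with the sum taken over that family.

Apply this once to all levels $j\ge\max(k,1)$ together, and separately to each level $1\le j<k$. By \eqref{weights}, the first term of \eqref{expansion} is at most $C\theta_{Q_0(Y_0)}\sV_0$. Using \eqref{theta} and $\sV_j\le2^{\alpha(k-j)}\sV_k$, we conclude that
\[
\int_0^1f(Y_t)\dd t\le C\|f\|_{L^d}\sV_k+C\|f\|_{L^{p_1}}\sum_{j=0}^k4^{\alpha j}\sV_j\le C\big(\|f\|_{L^d}+4^{\alpha k}\|f\|_{L^{p_1}}\big)\sV_k .\qedhere
\]
\end{proof}

\section{Proof of main results}\label{sec:proof}
We first prove \eqref{higher}. We then bound the flows of smooth approximations of $b$, and finally show that every solution is the limit of these flows.

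Call a Borel function $F:[0,1]\times\Rd\to[0,\infty]$ \emph{admissible} if it is a finite sum of nonnegative functions of the following three kinds:
\begin{enumerate}[(1)]
\item $h_0(t)$ with $h_0\in L^2(0,1)$;
\item $h\in\LL^q_p$ with $(p,q)$ critical and $q<\infty$;
\item $g(x)$ with $g\in L^d(\Rd)$, allowed only if $d\ge3$.
\end{enumerate}
Under Assumption~\ref{ass}, $|b|$ is bounded everywhere on $[0,1]\times\Rd$ by an admissible function. Indeed, we may decrease $q_i$ until $d/p_i+2/q_i=1$, and then $q_i<\infty$. If $p_i=\infty$, we replace $h_i$ by $\|h_i(t,\cdot)\|_{L^\infty}$. The restriction of $|b|$ to the exceptional null set is of the second kind.

\begin{proposition}\label{prop.apriori}
Let $F$ be admissible. There is $\delta\in(0,1)$ such that almost surely the following holds, where
\[
\cK_K=\Big\{\psi\text{ absolutely continuous}:|\psi_0|+\int_0^1|\dot\psi_t|^{1+\delta}\dd t\le K\Big\}.
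\]
\begin{enumerate}[(i)]
\item For each $R$ there is $K=K(\omega,R)$ such that $\cK_K$ contains every absolutely continuous $\psi$ with $|\psi_0|\le R$ and $|\dot\psi_t|\le F(t,W_t+\psi_t)$ for a.e.\ $t$.
\item For each $K$ there is $C=C(\omega,K)$ such that, for all $\psi\in\cK_K$ and $k\ge0$,
\[
\int_0^1(F\1_{F>2^k})(t,W_t+\psi_t)\dd t\le C2^{-\delta k}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
If $d\le2$, define $\cV_k$ with $\alpha=1/16$. We claim that there are $\delta\in(0,\alpha/4]$, a deterministic sequence $\eps_k\to0$ and a finite random variable $\xi$ such that, almost surely, for all $k\ge0$ and all absolutely continuous $\psi$,
\begin{equation}\label{tail}
\int_0^1(F\1_{F>2^k})(t,W_t+\psi_t)\dd t\le\eps_k\cV_k(\psi)+\xi4^{-\delta k}\np .
\end{equation}
If $F$ has at most $2^l$ summands $F_i$, then $F\1_{F>2^k}\le2^l\sum_iF_i\1_{F_i>a}$ with $a=2^{k-l}$. For a summand of the first kind use $h_0\1_{h_0>a}\le h_0^2/a$. For the second kind use $h\1_{h>a}\le a^{1-\lambda}h^\lambda$ and Lemma~\ref{lem.finite}(ii). For the third kind, $g_k=g\1_{g>a}$ satisfies
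\[
\|g_k\|_{L^d}+4^{\alpha k}\|g_k\|_{L^{d/(1+2\alpha)}}\le\|g_k\|_{L^d}+4^{\alpha l}\|g_k\|_{L^d}^{1+2\alpha}\longrightarrow0 .
\]
Apply Proposition~\ref{prop.Ld} to each $g_k$. The resulting variables $\xi_k$ have bounded expectations, so $\sup_k2^{-\alpha k/2}\xi_k<\infty$ almost surely. This proves \eqref{tail}. Part (ii) follows because $\cV_k(\psi)\le2^{-\delta k}K$ on $\cK_K$.

Let $\psi$ be as in (i) and put $T_k=\int_0^1|\dot\psi_t|\1_{|\dot\psi_t|>2^k}\dd t$. This is at most the left side of \eqref{tail}. Hence
\[
[\psi]_{[0,1]}\le2^k+T_k\le2^k+(\eps_k+\xi4^{-\delta k})\np .
\]
Choosing $k=k(\omega)$ large gives $\np\le C(\omega,R)$. Next, $\cV_k\le2^{-\alpha k}+2\sum_{i=0}^k2^{-\alpha(k-i)}T_i$. Put $A_k=\max_{i\le k}4^{\delta i}T_i$. Since $2\delta<\alpha$, \eqref{tail} gives
\[
4^{\delta k}T_k\le C\eps_k(1+A_k)+\xi\np .
\]
For all large $k$ we have $C\eps_k\le1/2$, and for the remaining $k$ we use $T_k\le\np$. Therefore $\sup_kA_k\le C(\omega,R)$. Finally, $\int_0^1|\dot\psi_t|^{1+\delta}\dd t\le1+2\sum_k2^{\delta k}T_k\le C(\omega,R)$.
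\end{proof}

The next lemma is the energy estimate of \cite{BFGM}, see also \cite{LZ}. We include a proof which covers all our exponents. Let $[\,\cdot\,]_{\kappa,R}$ denote the $\kappa$-H\"older seminorm on $B_R$.

\begin{lemma}\label{lem.flow}
Let $F$ be admissible. Let $\tilde b\in C_c^\infty([0,1]\times\Rd;\Rd)$ satisfy $|\tilde b|\le F$, and let $\tilde X$ be the flow of \eqref{SDE} with drift $\tilde b$. For all $\kappa\in(0,1)$, $m\ge1$, $R>0$ and $0\le s\le t\le1$,
\[
\E[\tilde X^{s,\cdot}_t]_{\kappa,R}^m\le C(F,\kappa,m,R).
\]
\end{lemma}
\begin{proof}
For each $\eta>0$ there is $G_\eta\in L^1(0,1)$ such that, for a.e.\ $t$,
\begin{equation}\label{form}
\|F(t,\cdot)\varphi\|_{L^2}^2\le\eta\|\nabla\varphi\|_{L^2}^2+G_\eta(t)\|\varphi\|_{L^2}^2,\qquad\varphi\in H^1(\Rd).
\end{equation}
This is clear for summands of the first kind. For the second kind, the H\"older and Gagliardo--Nirenberg inequalities give $\|h\varphi\|_{L^2}\le C\|h\|_{L^p}\|\varphi\|_{L^2}^{2/q}\|\nabla\varphi\|_{L^2}^{d/p}$, and Young's inequality applies. For the third kind, split $g$ into a bounded part and a part which is small in $L^d$, and use Sobolev's inequality.

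Fix $t$ and an even $m$. Let $u(s,x)$ be the tensor with entries $u_{i,a}=\E\prod_{l=1}^m\partial_{i_l}(\tilde X^{s,x}_t)^{a_l}$, where $i,a\in\{1,\dots,d\}^m$. It is smooth, bounded together with its derivatives, and constant at $s=t$. Since $m$ is even, $\E|\nabla\tilde X^{s,x}_t|^m\le C|u(s,x)|$. The backward Kolmogorov equation for the pair $(\tilde X,\nabla\tilde X)$ reads
\[
\partial_su_{i,a}+\tfrac12\Delta u_{i,a}+\tilde b\cdot\nabla u_{i,a}+\sum_{l=1}^m\sum_{k=1}^d(\partial_{i_l}\tilde b^k)\,u_{i[l\to k],a}=0,
\]
where $i[l\to k]$ is $i$ with its $l$-th entry replaced by $k$.

Let $\chi(x)=\exp(-\sqrt{1+|x|^2})$, $E(s)=\|\chi u\|_{L^2}^2$ and $D(s)=\|\chi\nabla u\|_{L^2}^2$. Multiply the equation by $2\chi^2u_{i,a}$, sum over the indices, and integrate by parts to remove the derivative from $\tilde b$. As $|\nabla\chi|\le\chi$, we get
\[
-E'+D\le C\int\chi^2(1+F)|u|(|u|+|\nabla u|)\dd x\le\tfrac12D+C\big(E+\|F\chi u\|_{L^2}^2\big).
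\]
By \eqref{form} with small $\eta$, it follows that $-E'\le C(1+G_\eta)E$. Gronwall's inequality gives $E(s)\le C$, and hence $\E\int_{B_R}|\nabla\tilde X^{s,x}_t|^m\dd x\le C$. For large $m$, Morrey's inequality finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.main}}]
Solutions can be restricted and concatenated. So it suffices to prove the theorem on each interval $[N,N+1]$, and by translation on $[0,1]$.

\textit{Step 1: approximation.} By mollification, choose $b^n\in C_c^\infty([0,1]\times\Rd;\Rd)$, supported in $[0,1]\times B_{n+1}$, such that $|b^n|\le2^n$ and
\[
\Delta_n:=\big|b^n-b\1_{|b|\le2^n,\,|x|\le n}\big|\quad\text{satisfies}\quad\|\Delta_n\|_{\LL^{d+2}_{d+2}}\le4^{-n}.
\]
The pair $(d+2,d+2)$ is critical. Adding $\sum_n2^n\Delta_n$ to an admissible majorant of $|b|$, we obtain an admissible $F$ with
\[
|b|\le F,\qquad|b^n|\le F,\qquad|b-b^n|\le F\1_{F>2^n}+2^{-n}F\quad\text{on }[0,1]\times B_n .
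\]
Let $\delta$ and $\cK_K$ be given by Proposition~\ref{prop.apriori} for this $F$. From now on constants may depend on $\omega$ and on a bound $R$ for the initial point. By part (ii) of that proposition, for each $K$ and all large $n$,
\begin{equation}\label{approx}
\sup_{\psi\in\cK_K}\int_0^1|b-b^n|(t,W_t+\psi_t)\dd t\le C_K2^{-\delta n}.
\end{equation}

Let $X^{n;s,x}$ be the flow with drift $b^n$. Let $Y$ be any solution with drift $b$ or $b^n$, on any subinterval of $[0,1]$, which starts in $B_R$. Extend $Y-W$ by constants to $[0,1]$. By part (i), it belongs to $\cK_K$, where $K$ depends only on $\omega$ and $R$.

\textit{Step 2: existence.} The set $\cK_K$ is compact for uniform convergence. Fix $s$ and $x$. Along a subsequence, $X^{n;s,x}$ converges uniformly on $[s,1]$ to some $Y=W+\psi$ with $\psi\in\cK_K$. For large $l\le n$, \eqref{approx} gives
\[
\int_s^1|b^n(t,X^{n;s,x}_t)-b(t,Y_t)|\dd t\le C2^{-\delta l}+\int_s^1|b^l(t,X^{n;s,x}_t)-b^l(t,Y_t)|\dd t .
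\]
Let $n\to\infty$ and then $l\to\infty$. This shows that $Y$ solves \eqref{ODE}.

\textit{Step 3: uniqueness.} We show that almost surely, for every $R$ and all large $n$, every solution $Y$ on an interval $[s,t]$ from a point $x\in B_R$ satisfies
\begin{equation}\label{rate}
|Y_t-X^{n;s,x}_t|\le C2^{-\delta n/2}.
\end{equation}
Put $j=8(d+2)n$. Fix $\kappa<1$ so close to $1$ that $4^{j(1-\kappa)}2^{-\kappa\delta n}\le2^{-3\delta n/4}$. Let $H_{n,R'}$ be the maximum of $[X^{n;u,\cdot}_v]_{\kappa,R'}$ over the endpoints $u\le v$ of intervals of $\cD_j$. By Lemma~\ref{lem.flow}, $\E H_{n,R'}^m\le C_{m,R'}16^j$ for every $m$. Apply Lemma~\ref{lem.finite}(i) to the components of $b^n$ with $p=q=d+2$. Then $\E\,\Xi(b^n)\le C2^nn^d$ and $r_j^{1/(2q)}=16^{-n}$. By the Borel--Cantelli lemma, almost surely, for all integers $n,R'\ge1$,
\[
H_{n,R'}\le C_{R'}2^{\delta n/4},\qquad\Xi(b^n)\le C4^n .
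\]

Let $t_0<\dots<t_M$ be the endpoints of intervals of $\cD_j$ which lie in $[s,t]$. On an interval of length at most $4^{-j}$, the difference $Y-X^{n;s,x}$ changes by at most
\[
\int_s^t|b-b^n|(r,Y_r)\dd r+2^{n+1}4^{-j}\le C2^{-\delta n}.
\]
So we may assume that there is at least one such endpoint, and it suffices to prove \eqref{rate} at time $t_M$. For the same reason, $a_0=|Y_{t_0}-X^{n;s,x}_{t_0}|\le C2^{-\delta n}$.

For $1\le i\le M$ put $Y^i=X^{n;t_{i-1},Y_{t_{i-1}}}$ and $a_i=|Y_{t_i}-Y^i_{t_i}|$. Then
\[
a_i\le\int_{t_{i-1}}^{t_i}|b-b^n|(r,Y_r)\dd r+\Big|\int_{t_{i-1}}^{t_i}[b^n(r,Y_r)-b^n(r,Y^i_r)]\dd r\Big| .
\]
The paths $Y-W$ and $Y^i-W$ agree at $t_{i-1}$. Their variations on $[t_{i-1},t_i]$, summed over $i$, are at most $C$ and $2^n$ respectively. By \eqref{approx} and two applications of Lemma~\ref{lem.finite}(i),
\[
\sum_{i=0}^Ma_i\le C2^{-\delta n}+C\,4^n16^{-n}2^n\le C2^{-\delta n}.
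\]
In particular, all points compared in the $a_i$ lie in a ball $B_{R'}$ with $R'=R'(\omega,R)$. Telescope the sequence $X^{n;t_i,Y_{t_i}}_{t_M}$ and use the flow property of $X^n$. This gives
\[
|Y_{t_M}-X^{n;s,x}_{t_M}|\le H_{n,R'}\sum_{i=0}^Ma_i^\kappa\le C2^{\delta n/4}\,4^{j(1-\kappa)}\,2^{-\kappa\delta n}\le C2^{-\delta n/2},
\]
which proves \eqref{rate}.

Steps 2 and 3 prove (B). Denote the unique solution by $X^{s,x}$. By \eqref{rate}, $X^n\to X$ locally uniformly in $(s,t,x)$. So $X$ is measurable, jointly continuous and adapted to the completed filtration of $W$. The semiflow property follows from uniqueness.

\textit{Step 4: regularity.} By Fatou's lemma, the bound of Lemma~\ref{lem.flow} holds for $X$. As in Step 3, it follows that almost surely, for all $\kappa<1$, $\eps>0$ and $R'$, there is $C$ with
\[
[X^{u,\cdot}_v]_{\kappa,R'}\le C2^{\eps j}\quad\text{for all $j$ and all endpoints $u\le v$ of intervals of }\cD_j .
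\]
Let $x,y\in B_R$ with $0<|x-y|\le1$, and let $j$ be the least integer with $r_j^\delta\le|x-y|$. By H\"older's inequality, a path in $\cK_K$ moves by at most $Cr_j^\delta$ in time $r_j^2$. So $X^{s,x}-X^{s,y}$ changes by at most $C|x-y|$ in such a time. Apply the last display to the first and last endpoints in $[s,t]$, if there are any. We obtain
\[
|X^{s,x}_t-X^{s,y}_t|\le C2^{\eps j}|x-y|^\kappa\le C|x-y|^{\kappa-\eps/\delta}.
\]
This gives every H\"older exponent below $1$.

Finally, apply what we have proved to the drift $-b(1-t,x)$ and the Brownian motion $W_{1-t}-W_1$. It follows that each terminal value is reached by exactly one solution, which depends continuously on that value. Hence $X^{s,\cdot}_t$ is a homeomorphism.
\end{proof}

\section{Counterexamples}\label{sec:counter}

\subsection{The endpoint \texorpdfstring{$C_tL^d_x$}{CtLd}}
We start from a Brownian motion with one jump. We repeatedly replace each jump by a small drift and by new jumps of smaller expected total size. Reducing an error step by step is the scheme of convex integration, used for this problem in \cite{LR}. Moving portions of mass one after another is an idea from \cite{Ku,BCK}.

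Fix $B\in C_c^\infty((0,1)\times\Rd;\Rd)$, supported in $(0,1)\times B_1$ and divergence-free if $d\ge2$, such that
\[
|B|\le1,\qquad\sup_t\|B(t,\cdot)\|_{L^d}\le1,\qquad c_0:=e_1\cdot\E\int_0^1B(t,W_t)\dd t>0 .
\]
For instance, take a field which is a small positive multiple of $e_1$ near $x=0$, and multiply it by a bump function supported at small times.

Let $\zeta$ be the value at time $1$ of the solution from $0$ with drift $\eps B$. Since $B$ is Lipschitz, $e_1\cdot\E\zeta=c_0\eps+O(\eps^2)$. So for $\eps\le\eps_0$, with $\eps_0\le1$ small, we have $e_1\cdot\E\zeta\ge c_0\eps/2$ and $\E|\zeta|^2\le C_*:=2d+2$. Put $A=2C_*/(c_0\eps)\ge1$ and $c_*=c_0^2/(16C_*)$. Then
\begin{equation}\label{gain}
\E|Ae_1-\zeta|\le\big(\E|Ae_1-\zeta|^2\big)^{1/2}\le A-e_1\cdot\E\zeta+\frac{\E|\zeta|^2}{2A}\le A(1-2c_*\eps^2).
\end{equation}
Below, $(\cF_t)$ is a filtration for which $W$ is a Brownian motion. The \emph{time support} of a field is the projection of its support to the time axis.

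\begin{lemma}\label{lem.jump}
Let $\eps\in(0,\eps_0]$, $\tau\ge0$ and $\eta>0$. Let $U,U'$ be integrable $\cF_\tau$-measurable random vectors with $m=\E|U'-U|>0$. There are a deterministic field $\beta\in C_c^\infty((\tau,\tau+\eta)\times\Rd;\Rd)$ and an adapted process
\[
Z_t=U+W_{\tau,t}+\int_\tau^t\beta(s,Z_s)\dd s+J_t,\qquad t\in[\tau,\tau+\eta],
\]
with the following properties.
\begin{enumerate}[(i)]
\item $\sup_t\|\beta(t,\cdot)\|_{L^d}\le\eps$, and $\beta$ is divergence-free if $d\ge2$.
\item $J$ is a sum of jumps at finitely many deterministic times in $[\tau,\tau+\eta)$, none of which is in the time support of $\beta$.
\item $Z_{\tau+\eta}=U'+W_{\tau,\tau+\eta}$.
\item The expected total size of the jumps is at most $(1-c_*\eps^2)m$, and $\E\int|\beta(s,Z_s)|\dd s\le C\eps^2m$ with $C=C(B,d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho>0$. Choose a finite $\cF_\tau$-measurable partition $E_1,\dots,E_M$ and points $x_i\ne y_i$ with
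\[
\sum_i\E\big[\1_{E_i}(|U-x_i|+|U'-y_i|)\big]\le\rho .
\]
For a large integer $n$ put $a_i=|y_i-x_i|/(nA)$ and $z_{i,l}=x_i+\frac ln(y_i-x_i)$. Let $O_i$ be an orthogonal map sending $e_1$ to the direction of $y_i-x_i$.

Starting at $\tau$, lay out consecutive time slots $(i,l)$, with $1\le i\le M$ and $0\le l<n$, in lexicographic order. Slot $(i,l)$ has length $a_i^2$. The total length is $O(1/n)$, which is less than $\eta$ for large $n$. If slot $(i,l)$ begins at $t_0$, define on it
\[
\beta(t,x)=\frac\eps{a_i}\,O_iB\Big(\frac{t-t_0}{a_i^2},\frac{O_i^{-1}(x-z_{i,l})}{a_i}\Big).
\]
This gives (i).

Inside the slots $Z$ has no jumps. On $E_i$ we prescribe its jumps as follows. At the beginning of slot $(i,l)$ it jumps to $z_{i,l}$. At the beginning $t$ of a slot $(k,l)$ with $k<i$ it jumps to $U+W_{\tau,t}$. At the beginning $t$ of a slot with $k>i$, and at the end $t$ of the last slot, it jumps to $U'+W_{\tau,t}$. This gives (ii) and (iii).

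Let $w$ be the supremum of $|W_{\tau,t}|$ over all slots, so that $\E w\to0$ as $n\to\infty$. We work on $E_i$. Given the past, the position at the end of slot $(i,l)$ has the law of $z_{i,l}+a_iO_i\zeta$. By \eqref{gain}, its expected distance from $z_{i,l+1}$ is at most $(1-2c_*\eps^2)|y_i-x_i|/n$. The integral of $|\beta|$ over this slot is at most $\eps a_i$. Entering at $x_i$ and leaving from $y_i$ costs at most $|U-x_i|+|U'-y_i|+2w$ in additional jumps.

In a slot $(k,l)$ with $k\ne i$, the drift acts on $Z$ only if $z_{k,l}$ is within $w+a_k$ of $U$ or $U'$. For fixed $k$ this happens for at most $C(1+w/a_k)$ values of $l$. Each such slot adds at most $a_k$ to the integral of $|\beta|$ and to the next jump. The expected contribution of all these slots is at most $CM(\E w+\max_ka_k)$, which tends to $0$ as $n\to\infty$.

So the expected total size of the jumps is at most $(1-2c_*\eps^2)(m+\rho)+\rho+o(1)$. The expected integral of $|\beta|$ is at most $\eps(m+\rho)/A+o(1)$. Taking $\rho$ small and then $n$ large gives (iv).
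\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.endpoint}}]
We may assume $\eps\le\eps_0$, and we put $\eps_n=\eps/\sqrt n$. Let $\varsigma$ be a symmetric random sign independent of $W$, and let $(\cF_t)$ be generated by $\varsigma$ and $W$. Start from $Y^0_t=W_t+\varsigma e_1\1_{t\ge1/2}$. We construct fields $\beta_n$ with disjoint compact time supports in $(0,1)$, and adapted processes
\[
Y^n_t=W_t+\sum_{k=1}^n\int_0^t\beta_k(s,Y^n_s)\dd s+J^n_t .
\]
Here $J^n$ is a sum of jumps at finitely many deterministic times in $(0,1)$, outside the time supports of $\beta_1,\dots,\beta_n$. Let $m_n$ be the expected total size of these jumps, so that $m_0=1$.

Given $Y^{n-1}$, discard the jump times at which the jump is almost surely zero. Choose $\eta$ so small that the windows $[\tau,\tau+\eta]$ after the remaining jump times $\tau$ are disjoint, lie in $(0,1)$, and avoid the earlier time supports. On such a window $Y^{n-1}_t=Y^{n-1}_\tau+W_{\tau,t}$. Apply Lemma~\ref{lem.jump} there with $\eps_n$, $U=Y^{n-1}_{\tau-}$ and $U'=Y^{n-1}_\tau$. Let $Y^n$ be the resulting process on each window, and let $Y^n=Y^{n-1}$ elsewhere. By (iii) the two definitions match at the end of each window. Let $\beta_n$ be the sum of the new fields. By (iv),
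\[
m_n\le(1-c_*\eps_n^2)m_{n-1},\qquad\E\int_0^1|\beta_n(s,Y^n_s)|\dd s\le C\eps_n^2m_{n-1}\le C(m_{n-1}-m_n).
\]
Since $\sum\eps_n^2=\infty$, we have $m_n\to0$. The expected integrals are summable, so
\[
Y_t=W_t+\sum_{k\ge1}\int_0^t\beta_k(s,Y^k_s)\dd s
\]
is a continuous adapted process.

For $n\ge k$ we have $Y^n=Y^k$ on the time support of $\beta_k$. Therefore $\E\sup_t|Y_t-Y^n_t|\to0$, and almost surely $Y=Y^k$ on that time support. Thus $Y$ solves \eqref{SDE} with $b=\sum_k\beta_k$, and $\E\int_0^1|b(t,Y_t)|\dd t<\infty$. Also $Y_1=Y^0_1=W_1+\varsigma e_1$.

The time supports are disjoint and $\eps_k\to0$. So the series for $b$ converges in $C([0,1];L^d)$, its norm is at most $\eps$, and at each time at most one term is nonzero. The two values of $\varsigma$ give the strong solutions $Y^\pm$.
\end{proof}

\subsection{Dimension one}
\begin{proof}[\textbf{Proof of Theorem~\ref{thm.low}(a)}]
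Choose $\gamma\in(0,1/2)$ with $(1-\gamma)p<1$, and let $\sigma(x)=1+(x_+\wedge1)^\gamma$. This function is continuous, bounded below by a positive constant and of bounded variation. By Nakao's theorem \cite{Na}, $\dd X=\sigma(X)\dd W$ therefore has unique strong solutions. Let $X$ start from $0$ and $X'$ from $z\in(0,1)$. Put $G(x)=\int_0^x\dd y/\sigma(y)$. By the It\^o--Tanaka and occupation formulas, $G(X)$ and $G(X')$ solve \eqref{ODE} with the drift
\[
b_0=-\tfrac12\sigma'\circ G^{-1}\in L^p(\R).
\]
We show that, for some $z$, the two paths meet in $[0,1]$ with positive probability. Read backwards from the meeting time, they are then two different solutions from one point for the drift $b=-b_0$ and the Brownian motion $W_{1-t}-W_1$.

Suppose instead that for every $z$ the martingale $Z=X'-X$ is almost surely positive on $[0,1]$. Let $\tau=1\wedge\inf\{t:Z_t=1\}$, so that $\PP(\tau<1)\le z$. Before $\tau$, on the set where $-Z/2\le X\le0$, we have $\sigma(X')-\sigma(X)\ge(Z/2)^\gamma$. It\^o's formula for $Z^{1-2\gamma}$ and localization give
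\[
\E\int_0^\tau Z_t^{-1}\1_{-Z_t/2\le X_t\le0}\dd t\le C\,\E\int_0^\tau Z_t^{-1-2\gamma}\big(\sigma(X'_t)-\sigma(X_t)\big)^2\dd t\le Cz^{1-2\gamma}.
\]
Let $\varphi$ be smooth with $\varphi(u)=|u+\frac14|$ outside $(-\frac12,0)$, and put $\Phi(x,y)=y\varphi(x/y)$ for $y>0$. Then $\nabla\Phi$ is bounded,
\[
|\nabla^2\Phi(x,y)|\le Cy^{-1}\1_{-y/2\le x\le0},\qquad\big|\Phi(x,y)-|x|\big|\le Cy .
\]
It\^o's formula for $\Phi(X,Z)$ now gives $\E|X_\tau|\le Cz^{1-2\gamma}$. Letting $z\to0$, we get $\E|X_1|=0$. This contradicts $\E X_1^2\ge1$.
\end{proof}

\subsection{Dimension two}
We find a change of measure under which two very close solutions separate. Its cost is small enough for the second moment method to produce exceptional starting times.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.low}(b)}]
\textit{Step 1: a change of measure.} Let $n_0$ be a large integer and let $N>n_0$ be an integer. Consider two solutions $X$ and $X'=X+Ze_1$ with $Z>0$, driven by the same $W$. We only use them in a region where $b$ is smooth. Write $X=e^{-u}(\cos\theta,\sin\theta)$ and put
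\begin{gather*}
\eps=u^{-3/4},\qquad\dd\sigma=|X|^{-2}\dd t,\qquad G=2\eps\cos\theta+\tfrac12\eps^2\cos2\theta,\\
v=G-\log Z,\qquad y=u-G-0.95\,v .
\end{gather*}
Choose deterministic initial points with $v=N$ and $y=0$. Let $\tau$ be the first time at which $v\in\{n_0,2N\}$, or $|y|=v/100$, or $t=1$. All processes are stopped at $\tau$. Up to this time,
\[
0.93\,v\le u\le0.97\,v,\qquad Z/|X|\le e^{-v/50}.
\]
In Steps 1 and 2, constants are absolute, and $o(1)$ tends to zero as $n_0\to\infty$, uniformly in $N$.

The martingale parts of $u$ and $\theta$ are orthogonal, and each has quadratic variation $\dd\sigma$. Their drifts are $-\eps\cos\theta\dd\sigma$ and $-\eps\sin\theta\dd\sigma$. Taylor's formula for $b$, together with $\eps/u=o(\eps^2)$, gives
\[
-\dd\log Z=\big(\eps\cos\theta+o(\eps^2)\big)\dd\sigma .
\]
Put $\varrho=-yv^{-15/8}$, so that $\varrho=o(\eps)$. Use Girsanov's theorem to add $\varrho\dd\sigma$ to the drift of $u$ and $2\eps\sin\theta\dd\sigma$ to the drift of $\theta$, up to time $\tau$. For fixed $N$ this adds a bounded drift to $W$. Let $\QQ$ be the new measure and $D_t$ its density process.

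Under $\QQ$, the drift of $G$ per unit of $\sigma$ is
\[
\tfrac12\partial_\theta^2G+\eps\sin\theta\,\partial_\theta G+o(\eps^2)=-\eps\cos\theta-\eps^2+o(\eps^2),
\]
and that of $\log D$ is $2\eps^2\sin^2\theta+\varrho^2/2=\eps^2(1-\cos2\theta)+o(\eps^2)$. Put $\Gamma=\log D-\frac12\eps^2\cos2\theta+\frac54v$. Write $O(a)\dd M$ for a martingale term with quadratic variation at most $Ca^2\dd\sigma$. Then, under $\QQ$,
\begin{equation}\label{dyn}
\begin{aligned}
\dd v&=-(1+o(1))\eps^2\dd\sigma+O(\eps)\dd M,\\
\dd\Gamma&=-(\tfrac14+o(1))\eps^2\dd\sigma+O(\eps)\dd M,\\
\dd y&=(\varrho+O(\eps^2))\dd\sigma+O(1)\dd M .
\end{aligned}
\end{equation}

\textit{Step 2: a likely event.} For integers $n_0\le n\le N$ put $\tau_n=\tau\wedge\inf\{t:v_t=n\}$. Thus $\tau_N=0$ and $\tau_{n_0}=\tau$. Let $E_N$ be the event on which
\begin{gather*}
v_\tau=n_0,\qquad\int_0^\tau\big(|b(X_t)|^{3/2}+|b(X'_t)|^{3/2}\big)\dd t\le1,\\
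\tau_n\le e^{-1.8n}\quad\text{and}\quad D_\tau\le e^{1.5n}D_{\tau_n}\qquad\text{for all }n_0\le n\le N .
\end{gather*}
We claim that $\QQ(E_N)=1-o(1)$.

Let $h$ be a primitive of $v\mapsto e^{-c|v-n|}$, with $c$ small. It is bounded, and by \eqref{dyn} the drift of $h(v)$ is at most $-\frac12h'(v)\eps^2\dd\sigma$. Hence, for every integer $n\ge n_0$,
\begin{equation}\label{occ}
\E_\QQ\int_0^\tau\1_{v\in[n,n+1]}\dd\sigma\le Cn^{3/2}.
\end{equation}
Since $\dd t\le e^{-1.86v}\dd\sigma$, it follows that $\E_\QQ\tau_n\le Cn^{3/2}e^{-1.86n}$. Since $(|b(X)|^{3/2}+|b(X')|^{3/2})\dd t\le Ce^{-u/2}\dd\sigma$, the integral in the definition of $E_N$ has $\QQ$-expectation $o(1)$. By Markov's inequality, the bound on this integral and all the bounds on $\tau_n$ hold with $\QQ$-probability $1-o(1)$. They imply $\tau<1$.

By \eqref{dyn} and $|y|\le v$, the drift of $(y/v)^{64}$ per unit of $\sigma$ is at most
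\[
v^{-64}y^{62}\big(C-64y^2v^{-15/8}\big)\le Cv^{-4}.
\]
So \eqref{occ} gives $\QQ(|y_\tau|=v_\tau/100)\le C\sum_{n\ge n_0}n^{-5/2}=o(1)$.

Finally, for small $c$ both $e^{cv}$ and $e^{c\Gamma}$ are $\QQ$-supermartingales. Therefore $\QQ(v_\tau=2N)\le e^{-cN}$ and $\QQ(\Gamma_\tau-\Gamma_{\tau_n}>n/4)\le e^{-cn/4}$. If $v_\tau=n_0$ and $\Gamma_\tau-\Gamma_{\tau_n}\le n/4$, then
\[
\log(D_\tau/D_{\tau_n})\le\tfrac n4+\tfrac54(n-n_0)+1\le1.5n .
\]
This proves the claim. We now fix $n_0$ so that $\QQ(E_N)\ge1/2$ for all $N>n_0$.

\textit{Step 3: exceptional times.} The variable $\Phi=D_\tau\1_{E_N}$ is a functional of $W$ with $1/2\le\E\Phi\le1$. Let $\Phi_s$ be the same functional of $W_{s+\cdot}-W_s$. For $\ell\in(0,1]$, let $n$ be the least integer in $[n_0,N]$ with $e^{-1.8n}\le\ell$, or $n=N$ if there is none. Then $\tau_n\le\ell$ on $E_N$, and so
\[
\Phi\le C\ell^{-5/6}D_{\tau_n\wedge\ell}
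\]
with $C$ independent of $N$. The variable $D_{\tau_n\wedge\ell}$ has mean one and is independent of $\Phi_\ell$. Hence $\E[\Phi_s\Phi_{s'}]\le C|s-s'|^{-5/6}$ for distinct $s,s'\in[0,1]$. Thus $\int_0^1\Phi_s\dd s$ has mean at least $1/2$ and a second moment bounded uniformly in $N$. It is therefore positive with probability at least some $c>0$ independent of $N$. With probability at least $c$, this happens for infinitely many $N$.

Fix such an $\omega$. For infinitely many $N$ we have a pair of solutions on an interval $[s_N,t_N]\subset[0,2]$. Their initial points tend to $0$, and their terminal points are at distance at least $e^{-n_0-1}$ from each other. They stay in $B_{1/4}$, and the integral of $|b|^{3/2}$ along each of them is at most $1$. So they are equicontinuous. Along a subsequence they converge to two different continuous paths on an interval $[s,t]$, both starting at $0$.

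Since $|b(x)|\to\infty$ as $x\to0$, Fatou's lemma shows that the limit paths are nonzero at almost every time. The drift is continuous on $B_{1/4}\setminus\{0\}$, and it is uniformly integrable along the approximating solutions. Hence both limit paths solve \eqref{ODE}.
\end{proof}

\subsection{Supercritical exponents}
\begin{proof}[\textbf{Proof of Corollary~\ref{cor}}]
Sufficiency is contained in Theorem~\ref{thm.main}. Theorems~\ref{thm.endpoint} and~\ref{thm.low} exclude the case $(p,q)=(d,\infty)$, the case $d=1$, $p<2$, and the time-independent case $d=p=2$. Only supercritical exponents remain. Examples of this kind are well known (compare \cite{GG}), and we give short ones for completeness. Recall that for $\gamma<1/2$, almost surely $|W_t|\le t^\gamma/4$ for all small $t$.

Let $d/p+2/q>1$. Put $b(t,x)=\pm\gamma t^{\gamma-1}e_1$ for $t>0$ and $x\in B(\pm t^\gamma e_1,t^\gamma/2)$, and $b=0$ elsewhere. Then $\|b(t,\cdot)\|_{L^p}=Ct^{\gamma-1+\gamma d/p}$, which is in $L^q(0,T)$ if $\gamma<1/2$ is close to $1/2$. Both $W_t+t^\gamma e_1$ and $W_t-t^\gamma e_1$ are solutions for small $t$.

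In the time-independent case let $p<d$. Choose $1<a<d/p$ and put $\gamma=1/(1+a)$. Write $x=(x_1,x')$. Let $b(x)=\operatorname{sign}(x_1)|x_1|^{-a}e_1$ if $|x'|\le|x_1|$ and $0<|x_1|\le1$, and let $b=0$ elsewhere. Then $b\in L^p$. For small $t>0$, the functions $t^\gamma/2$ and $t^\gamma/\gamma$ are a subsolution and a supersolution of $\dot\phi=(\phi+W^1)^{-a}$. Start solutions between them at times tending to $0$ and pass to a limit along a subsequence. This gives a solution $\phi$ between them. Then $W+\phi e_1$ solves \eqref{ODE} from the origin, and its first coordinate is positive for small $t>0$. By symmetry there is another solution whose first coordinate is negative.
\end{proof}

\end{document}
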